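\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Mod}{\operatorname{Mod}}

\title[Central idempotent measures]
{Central idempotent measures on locally compact groups: structure theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

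\begin{abstract}
For an arbitrary locally compact group $G$ we determine the central
idempotents of the measure algebra $M(G)$. Each is carried by a compact
normal subgroup and is a finite sum of measures $f\,m_K$, where $m_K$ is the
Haar measure of a compact subgroup $K$ with finitely many conjugates and $f$
is a linear combination of characters of $K$. This extends the idempotent
theorems of Cohen for abelian groups and of Rider for connected compact
groups. The main tool is a polar decomposition of measurable group-like
elements. For compact $G$ we obtain a description of the complemented
two-sided ideals of $L^1(G)$. We also prove the conjecture of Azimifard,
Samei and Spronk that, for compact $G$, the centre of $L^1(G)$ is amenable
only if $G$ is virtually abelian.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact abelian group. If $K$ is a compact subgroup with
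Haar probability measure $m_K$, and $\chi$ is a character of $K$, then
$\chi\,m_K$ is an idempotent of the convolution algebra $M(G)$. Completing
work of Helson \cite{helson} and Rudin \cite{rudin59}, Cohen \cite{cohen}
proved that every idempotent of $M(G)$ has the form
\[
\mu=\sum_{j=1}^k n_j\,\chi_j\,m_{K_j},\qquad n_j\in\Z .
\]
Equivalently, the indicator function of a subset of $\wh G$ is a
Fourier-Stieltjes transform exactly when the subset lies in the ring
generated by the open cosets.

For non-abelian groups the problem splits in two. The idempotents of the
Fourier-Stieltjes algebra were found by Host \cite{host}, and his theorem
underlies the work of Ilie and Spronk \cite{IS} on homomorphisms of Fourier
algebras. In $M(G)$ an idempotent can be conjugated by any invertible
measure, so an answer like Cohen's can be expected only for the
\emph{central} idempotents. If $G$ is compact, one is then asking for the
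subsets $E$ of $\wh G$ for which there is a measure $\mu$ with
\[
\int_G\pi(x)\,d\mu(x)=1_E(\pi)\,I,\qquad \pi\in\wh G .
\]
Rider answered this for the unitary groups \cite{rider70}. With the help of a
theorem of Ragozin \cite{ragozin}, he then treated all connected compact
groups, and certain product groups \cite{rider73}. In these cases $\mu$ is a
finite sum of measures which are absolutely continuous on closed normal
subgroups. He also showed that this description fails for disconnected
groups. For non-compact $G$ there is the prior question of whether $\mu$ is
carried by a compact subgroup. This is known for groups with small invariant
neighbourhoods (\cite{rider71}; see also \cite{MM}) and for connected groups
\cite{GMR}. As far as we know, both the structure problem for general compact
groups and the support problem for general locally compact groups have
remained open. The first is open already for profinite groups.

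We solve both problems. Every central idempotent on a locally compact group
is carried by a compact normal subgroup, and has the form
\[
\mu=\sum_{j=1}^k f_j\,m_{K_j},
\]
where each $K_j$ is a compact subgroup with \emph{finitely many conjugates}
and $f_j$ is a linear combination of irreducible characters of $K_j$. The
number $k$ is bounded in terms of $\norm\mu$ alone. Conversely, on a compact
group every central measure of this form is a linear combination of central
idempotents.

Our method resembles the way Ludwig, Spronk and Turowska \cite{LST}
analyse the spectrum of a Beurling-Fourier algebra. A point of that spectrum
is a group-like field of operators $\theta$ over $\wh G$. By polar
decomposition $|\theta|$ is group-like, and so are its powers. Hence a
non-trivial $|\theta|$ gives a continuous family of points of the spectrum
\cite[Prop.~2.1, Prop.~4.1 and Thm.~4.7]{LST}. We run a similar argument on the
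other side of the duality, with measurable fields of operators over $G$.
Centrality forces the absolute value of an irreducible field to be a scalar
function $r$. The path $s\mapsto r^s\mu$ then consists of commuting
idempotents, and so is constant. For abelian groups these fields are the
generalised characters of \v Sre\u\i der \cite{sreider}, and the use of their
absolute values in the study of idempotents goes back to Taylor
\cite{taylor}. Our compactness argument descends from the proof of Cohen's
theorem by Amemiya and It\^o \cite{AI}. We need neither structure theory of
compact groups nor estimates on their characters.

In Section~\ref{sec:def} we introduce finite-valued measures, and give an
example which shows why the usual induction on the norm is not available. In
Section~\ref{sec:support} we prove a spectral gap inequality and use it to
solve the support problem. The polar decomposition is the subject of
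Section~\ref{sec:polar}. In Section~\ref{sec:main} we prove the main result,
Theorem~\ref{thm:main}. For compact $G$ we then identify the sets $E$ above,
and with them the complemented two-sided ideals of $L^1(G)$.

Section~\ref{sec:amen} concerns one particular set, the diagonal of
$\wh G\times\wh G$. Azimifard, Samei and Spronk \cite{ASS} conjectured that
the centre $ZL^1(G)$ of the group algebra of a compact group is amenable if
and only if $G$ is virtually abelian. They proved non-amenability for groups
with non-abelian identity component and for infinite products of non-abelian
finite groups. The ``if'' part was established by Alaghmandan and Crann
\cite{AC}. We prove the ``only if'' part for all compact groups.

\section{Finite-valued measures. Definition and examples}\label{sec:def}

All measures are finite Radon measures, products of measures are Radon
products, and subgroups are closed. Let $G$ be a locally compact group. We
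write $\lambda\mapsto\lambda^*$ for the involution of $M(G)$, and
$\pi(\lambda)=\int\pi\,d\lambda$ for a unitary representation $\pi$. Put
\[
\alpha_g(x)=gxg^{-1},\qquad
\alpha_g\lambda=\delta_g*\lambda*\delta_{g^{-1}} .
\]
A measure $\lambda$ is central in $M(G)$ if and only if
$\alpha_g\lambda=\lambda$ for all $g$, and in that case $|\lambda|$ is
central too. The \emph{support group} of $\lambda$ is the smallest closed
subgroup containing $\supp\lambda$.

If $G$ is compact and $\pi\in\wh G$, then $d_\pi$ is the degree of $\pi$,
$\chi_\pi$ is its character, and $\psi_\pi=\chi_\pi/d_\pi$. For a central
measure $\lambda$ we have
\[
\pi(\lambda)=\hat\lambda(\pi)I,\qquad\text{where}\quad
\hat\lambda(\pi)=\int_G\psi_\pi\,d\lambda .
\]
The multiplicity of an irreducible representation $\rho$ in a representation
$\sigma$ is denoted by $[\sigma:\rho]$. We shall use Clifford's theorem: if
$N$ is a normal subgroup of the compact group $G$ and $\pi\in\wh G$, then
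$\pi|_N$ is a multiple of the direct sum of the members of one finite
$G$-orbit in $\wh N$.

\begin{definition}
Let $\Lambda$ be a finite subset of $\C$ which contains $0$ and at least one
other point. Put
\[
P_\Lambda(z)=\prod_{a\in\Lambda}(z-a),\qquad
\gamma=\gamma_\Lambda=\min\{|a-b|:a,b\in\Lambda,\ a\ne b\}.
\]
A measure $\mu$ on a locally compact group is \emph{$\Lambda$-valued} if it
is central and $P_\Lambda(\mu)=0$ in the measure algebra. It is
\emph{finite-valued} if this holds for some $\Lambda$.
\end{definition}

The central idempotents are the $\{0,1\}$-valued measures. By Lagrange
interpolation, their linear span is the set of finite-valued measures. On a
compact group, a central measure $\mu$ is $\Lambda$-valued if and only if
$\hat\mu$ takes its values in $\Lambda$.

\begin{lemma}\label{lem:rigid}
Let $A,B$ be commuting elements of a unital Banach algebra with
$P_\Lambda(A)=P_\Lambda(B)=0$. If $\norm{A-B}<\gamma$, then $A=B$.
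\end{lemma}

\begin{proof}
The products $p_{ab}$ of the spectral idempotents of $A$ at $a\in\Lambda$ and
of $B$ at $b\in\Lambda$ add up to $1$, and $(A-B)p_{ab}=(a-b)p_{ab}$. Thus
$p_{ab}=0$ unless $a=b$.
\end{proof}

\begin{proposition}\label{prop:converse}
Let $G$ be a compact group.

{\bf (i)} If $K$ is a subgroup with finitely many conjugates and
$\rho\in\wh K$, then the function
\[
p_{K,\rho}(\pi)=\frac{[\pi|_K:\rho]}{d_\pi}
=\int_K\psi_\pi\overline{\chi_\rho}\,dm_K
\]
takes finitely many values on $\wh G$.

{\bf (ii)} Let $\mu=\sum_{j=1}^kf_j\,m_{K_j}$, where each $K_j$ has finitely
many conjugates and $f_j$ is a linear combination of irreducible characters
of $K_j$. If $\mu$ is central, then it is finite-valued.
\end{proposition}

\begin{proof}
(i) The normaliser $N$ of $K$ is open. It contains an open normal subgroup
$U$ of $G$, of index $n$ say. Let $\pi\in\wh G$. The irreducible constituents
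of $\pi|_U$ have a common degree $d$, and $\pi$ is contained in the
representation induced from any one of them. Hence $d_\pi=bd$ with
$1\le b\le n$. Every subrepresentation of $\pi|_N$ has degree divisible by
$d$.

Let $q$ be the size of the $N$-orbit of $\rho$. If $q$ is infinite, then
$p_{K,\rho}=0$. Otherwise $[\theta|_K:\rho]$ equals $0$ or
$d_\theta/(qd_\rho)$ for each $\theta\in\wh N$. Summing over the constituents
of $\pi|_N$, we get $p_{K,\rho}(\pi)=a/(bqd_\rho)$ for an integer $a$ with
$0\le a\le b$.

(ii) The function $\hat\mu$ is a linear combination of finitely many
functions $p_{K_j,\rho}$.
\end{proof}

\begin{example}\label{ex}
(1) Let $G=\T^2\rtimes\Z_2$, where $\Z_2$ exchanges the coordinates. Then
\[
m_{\T\times\{1\}}+m_{\{1\}\times\T}-m_{\T^2}
\]
is a central idempotent. Thus non-normal subgroups cannot be avoided; compare
\cite{rider73}.

(2) Let $G=\T^3\rtimes S_3$. For $\{i,j,l\}=\{1,2,3\}$ let $K_{ij}$ be
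generated by the transposition $(ij)$ and the circle
$\{t:t_it_j=t_l=1\}$. These three subgroups form a conjugacy class. Let
$K=\{t:t_1t_2t_3=1\}\rtimes S_3$, and regard the two-dimensional irreducible
representation $\theta$ of $S_3$ as a representation of $K$. The measures
\[
\mu_1=m_{K_{12}}+m_{K_{13}}+m_{K_{23}},\qquad
\mu_2=3(1+\chi_\theta)\,m_K
\]
are central and mutually singular.

Let $\pi\in\wh G$ lie over $(a,b,c)\in\Z^3$. If $a,b,c$ are not all equal,
then $\hat\mu_1(\pi)\in\{0,1\}$ and $\hat\mu_2(\pi)=0$. If they are all
equal, then $\pi|_{S_3}$ is the trivial representation, the sign or $\theta$.
The common value of $\hat\mu_1(\pi)$ and $\hat\mu_2(\pi)$ is then $3$, $0$ or
$3/2$, respectively. So $\mu_1-\mu_2$ is a central idempotent whose two parts
do not have integer-valued transforms. For abelian groups one splits off an
integer-valued part, which lowers the norm by at least $1$. That induction
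breaks down here.
\end{example}

\section{The support of a finite-valued measure}\label{sec:support}

In this section $\mu$ is a non-zero $\Lambda$-valued measure on a locally
compact group $G$. We put $\nu=|\mu|$ and let $K$ be the support group of
$\mu$. Then $K$ is normal, and $\mu$ is also $\Lambda$-valued as a measure on
$K$.

\begin{proposition}\label{prop:gap}
Let $\sigma$ be a unitary representation of $K$, and let $v$ be orthogonal to
all invariant vectors of $\sigma$. Then
\[
\gamma^2\norm v^2\le\norm\mu\int_K\norm{\sigma(x)v-v}^2\,d\nu(x).
\]
\end{proposition}

\begin{proof}
Since $\nu$ is central, the positive operator
\[
D=\int_K(\sigma(x)-I)^*(\sigma(x)-I)\,d\nu(x)
\]
commutes with $\sigma(K)$. Let $0\le c<\gamma^2/\norm\mu$, and let $\sigma_0$
be the restriction of $\sigma$ to the spectral subspace of $D$ for $[0,c]$.
It suffices to show that $\sigma_0$ is trivial.

Let $\tau$ be the left regular representation of $K$. Put
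$A=(\sigma_0\otimes\tau)(\mu)$ and $B=I\otimes\tau(\mu)$. Both are
annihilated by $P_\Lambda$. They commute, because $B$ commutes with every
$\sigma_0(x)\otimes\tau(x)$. For a unit vector $\zeta$ the Cauchy-Schwarz
inequality gives
\begin{align*}
\norm{(A-B)\zeta}
&\le\int_K\norm{((\sigma_0(x)-I)\otimes I)\zeta}\,d\nu(x)\\
&\le\norm\mu^{1/2}\langle(D\otimes I)\zeta,\zeta\rangle^{1/2}
\le(c\norm\mu)^{1/2}<\gamma .
\end{align*}
By Lemma~\ref{lem:rigid}, $A=B$. Hence $\tau(h\mu)=0$ for every function of
the form $h(x)=\langle(\sigma_0(x)-I)\xi,\eta\rangle$. As $\tau$ is faithful
on $M(K)$, each such $h$ vanishes on $\supp\mu$. So $\sigma_0$ is trivial on
$\supp\mu$, and therefore on $K$.
\end{proof}

\begin{remark}
For compact $K$ and $\sigma\in\wh K$, the operator $D$ is a scalar
$\ell(\sigma)^2$. The triangle inequality gives
$\ell(\sigma)\le\ell(\pi)+\ell(\pi')$ whenever
$\sigma\subset\pi\otimes\pi'$. Thus $1+\ell$ is a weight on $\wh K$ in the
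sense of \cite{LST}, with $D$ in the role of the Casimir element. The
proposition says that this weight stays away from $1$ on the non-trivial
representations.
\end{remark}

The first half of the next proof is a standard argument on convolution
powers; compare \cite{foguel}.

\begin{theorem}\label{thm:support}
The support group $K$ is compact.
\end{theorem}

\begin{proof}
Let $\beta=\frac12(\delta_e+\nu/\norm\nu)$, a central probability measure on
$K$. Fix $x\in\supp\nu$ and an open neighbourhood $W$ of $x$ in $K$. Put
\[
\lambda=\frac{\nu|_W}{\nu(W)},\qquad
\kappa=\tfrac12(\delta_e+\lambda),\qquad
a=\frac{\nu(W)}{2\norm\nu}.
\]
Then $\beta=a\kappa+(1-a)\beta'$ for a probability measure $\beta'$, which
commutes with $\kappa$ because $\beta$ does. Expanding $\kappa^{*j}$ in
powers of $\lambda$, we find
\[
\norm{(\lambda-\delta_e)*\kappa^{*j}}\le c_j
:=2^{1-j}\binom{j}{\lfloor j/2\rfloor},
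\]
and $c_j\to0$. Therefore
\begin{equation}\label{eq:foguel}
\norm{(\lambda-\delta_e)*\beta^{*n}}
\le\sum_{j=0}^n\binom nj a^j(1-a)^{n-j}c_j\longrightarrow0
\qquad(n\to\infty).
\end{equation}

Fix a probability density $u\in L^1(K)$, and put
$u_n=u*\beta^{*n}=\beta^{*n}*u$. Then
\[
\norm{\delta_x*u_n-u_n}_1
\le\sup_{y\in W}\norm{\delta_x*u-\delta_y*u}_1
+\norm{(\lambda-\delta_e)*\beta^{*n}} .
\]
The first term is small when $W$ is small. By \eqref{eq:foguel}, the left
side thus tends to $0$ for every $x\in\supp\nu$. The unit vectors
$v_n=u_n^{1/2}$ of $L^2(K)$ satisfy
$\norm{\tau(x)v_n-v_n}^2\le\norm{\delta_x*u_n-u_n}_1$, where $\tau$ is the
left regular representation. By dominated convergence
\[
\int_K\norm{\tau(x)v_n-v_n}^2\,d\nu(x)\longrightarrow0 .
\]
Proposition~\ref{prop:gap} now shows that $\tau$ has a non-zero invariant
vector. Hence $K$ is compact.
\end{proof}

\section{Measurable group-like elements}\label{sec:polar}

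Let $H$ be a compact group. We call a positive central measure $\varpi$ on
$H$ \emph{admissible} if
\[
\varpi^*=\varpi,\qquad \varpi(\{e\})>0,\qquad \varpi*\varpi\ll\varpi .
\]
Fix such a measure. We identify $L^1(\varpi)$ with the space of measures
$\lambda\ll\varpi$, which is a closed unital $*$-subalgebra of $M(H)$. For
$\lambda\in L^1(\varpi)$ the map $x\mapsto\alpha_x\lambda$ is norm
continuous from $H$ to $L^1(\varpi)$. Indeed, $\varpi$ is central and the
continuous densities are dense.

\begin{definition}
A \emph{modulus} for $\varpi$ is a Borel function $r:H\to[0,1]$, taken modulo
$\varpi$-null sets, such that $r(e)=1$, $r(x^{-1})=r(x)$ for $\varpi$-almost
all $x$, and
\[
r(xy)=r(x)r(y)\quad\text{for $\varpi\times\varpi$-almost all }(x,y).
\]
The set of moduli is denoted by $\Mod(\varpi)$.
\end{definition}

For each modulus $r$, the map $\lambda\mapsto r\lambda$ is a unital
endomorphism of the algebra $L^1(\varpi)$. Products of moduli are moduli, and
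so are the powers $r^s$ for $s>0$.

\medskip\noindent{\bf Polar decomposition.}
Informally, a representation of $L^1(\varpi)$ is integration against a field
of contractions $w$ with $w(xy)=w(x)w(y)$ almost everywhere. The next result
says that in the irreducible case $|w|$ is a modulus. We formulate it with
vector-valued functions, so that no separability assumption is needed.

Let $\Pi$ be a unital $*$-representation of $L^1(\varpi)$ on a Hilbert space
$\cH$. It is contractive. Hilbert spaces have the Radon-Nikod\'ym property,
so every bounded operator $L^1(\varpi)\to\cH$ is integration against a
bounded Bochner measurable function, whose essential supremum norm is the
norm of the operator \cite[Ch.~III]{DU}. Hence for $\xi\in\cH$ there is a
unique $F_\xi\in L^\infty(\varpi;\cH)$ such that
\begin{equation}\label{eq:density}
\Pi(\lambda)\xi=\int_HF_\xi\,d\lambda,\qquad\lambda\in L^1(\varpi).
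\end{equation}
The map $\xi\mapsto F_\xi$ is linear and contractive.

\begin{proposition}\label{prop:polar}
If $\Pi$ is irreducible, then there is $r\in\Mod(\varpi)$ such that, for each
$\xi\in\cH$,
\[
\norm{F_\xi(x)}=r(x)\norm\xi\quad\text{for $\varpi$-almost all }x .
\]
\end{proposition}

\begin{proof}
We first show that for $\lambda'\in L^1(\varpi)$ and $\xi\in\cH$
\begin{equation}\label{eq:twist}
F_{\Pi(\lambda')\xi}(x)=\Pi(\alpha_x\lambda')F_\xi(x)
\quad\text{almost everywhere.}
\end{equation}
Given $\eps>0$, partition $H$ into finitely many Borel sets $W_j$ with points
$x_j$ such that $\norm{\alpha_x\lambda'-\alpha_{x_j}\lambda'}<\eps$ on $W_j$.
Since $\delta_x*\lambda'=(\alpha_x\lambda')*\delta_x$, every
$\lambda\in L^1(\varpi)$ satisfies
\[
\Bigl\|\lambda*\lambda'
-\sum_j(\alpha_{x_j}\lambda')*(\lambda|_{W_j})\Bigr\|\le\eps\norm\lambda .
\]
Applying $\Pi(\cdot)\xi$ and letting $\eps\to0$, we obtain
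\[
\Pi(\lambda)\Pi(\lambda')\xi
=\int_H\Pi(\alpha_x\lambda')F_\xi(x)\,d\lambda(x).
\]
Now \eqref{eq:twist} follows from the uniqueness in \eqref{eq:density}.

For $h\in L^\infty(\varpi)$ define a bounded operator $B_h$ on $\cH$ by
\[
\langle B_h\xi,\eta\rangle=\int_Hh\,\langle F_\xi,F_\eta\rangle\,d\varpi .
\]
Applying \eqref{eq:twist} to $\lambda'$ and to its adjoint, we see that
\[
\langle F_{\Pi(\lambda')\xi},F_\eta\rangle
=\langle F_\xi,F_{\Pi(\lambda')^*\eta}\rangle
\quad\text{almost everywhere.}
\]
Thus $B_h$ commutes with the range of $\Pi$, and is a scalar. As $h$ is
arbitrary, the class of the function $r=\norm{F_\xi(\cdot)}$ is the same for
all unit vectors $\xi$. Clearly $0\le r\le1$, and $r(e)=1$ because
$\Pi(\delta_e)=I$.

For a Borel set $W$, the essential supremum of $r$ on $W$ equals
\[
\sup\{\norm{\Pi(\lambda)}:\lambda\ll\varpi|_W,\ \norm\lambda\le1\}.
\]
Taking adjoints shows that this number is the same for $W$ and $W^{-1}$.
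Hence $r(x^{-1})=r(x)$ almost everywhere.

It remains to prove that $r$ is multiplicative. For a simple function
$Y=\sum_j1_{V_j}\xi_j$, with disjoint Borel sets $V_j$, put
$TY(x,y)=\sum_j1_{V_j}(y)F_{\xi_j}(x)$. Then
\begin{gather*}
\norm{TY(x,y)}=r(x)\norm{Y(y)}\quad\text{almost everywhere},\\
\iint TY(x,y)\,d\lambda(x)\,d\lambda'(y)=\Pi(\lambda)\int Y\,d\lambda'
\end{gather*}
for all $\lambda,\lambda'\in L^1(\varpi)$ with continuous densities. So $T$
extends to a bounded operator from $L^2(\varpi;\cH)$ to
$L^2(\varpi\times\varpi;\cH)$, and both identities persist. For $Y=F_\xi$ the
right side of the second identity is
\[
\Pi(\lambda*\lambda')\xi=\iint F_\xi(xy)\,d\lambda(x)\,d\lambda'(y).
\]
The functions $f(x)f'(y)$ with $f,f'\in C(H)$ span a dense subspace of
$L^2(\varpi\times\varpi)$. Therefore $TF_\xi(x,y)=F_\xi(xy)$ almost
everywhere. Taking norms gives $r(x)r(y)=r(xy)$.
\end{proof}

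\medskip\noindent{\bf Powers of a modulus.}
We now let the moduli act on a finite-valued measure.

\begin{proposition}\label{prop:finite}
Let $\mu\in L^1(\varpi)$ be $\Lambda$-valued.

{\bf (i)} Every $r\in\Mod(\varpi)$ agrees $|\mu|$-almost everywhere with the
indicator function of a set $E_r$.

{\bf (ii)} The family $\cE=\{E_r:r\in\Mod(\varpi)\}$, taken modulo
$|\mu|$-null sets, contains $H$ and is closed under intersections. It has
fewer than $3\,n!$ members, where $n=\lfloor\norm\mu/\gamma\rfloor$.
\end{proposition}

\begin{proof}
Let $r,r'\in\Mod(\varpi)$. Then $P_\Lambda$ annihilates $r\mu$ and $rr'\mu$.
Since $\mu$ is central it commutes with $r'\mu$. Multiplying by $r$, we see
that $r\mu$ commutes with $rr'\mu$. Lemma~\ref{lem:rigid} gives
\begin{equation}\label{eq:jump}
r\mu=rr'\mu\qquad\text{or}\qquad\norm{r\mu-rr'\mu}\ge\gamma .
\end{equation}

(i) The map $s\mapsto r^s\mu$ is norm continuous on $(0,\infty)$. By
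\eqref{eq:jump}, applied to $r^s$ and $r^{t-s}$ for $s<t$, it is locally
constant. Hence $r^2\mu=r\mu$.

(ii) We have $H=E_1$ and $E_r\cap E_{r'}=E_{rr'}$. By \eqref{eq:jump}, if
$E'\subsetneq E$ in $\cE$ then $|\mu|(E\setminus E')\ge\gamma$. So chains in
$\cE$ have bounded length, and $\cE$ has a least member.

Put $b_0=1$ and $b_j=1+jb_{j-1}$, so that
$b_j=j!\sum_{i\le j}1/i!<3\,j!$. We claim that if $E\in\cE$ and
$|\mu|(H\setminus E)<(j+1)\gamma$, then at most $b_j$ members of $\cE$
contain $E$. This is clear for $j=0$. For $j\ge1$, consider the members which
are minimal among those strictly containing $E$. Any two of them intersect in
$E$, so there are at most $j$ of them. Each has a complement of measure less
than $j\gamma$, and every member strictly containing $E$ contains one of
them. The claim follows by induction. Apply it to the least member of $\cE$,
with $j=n$.
\end{proof}

\section{The idempotent theorem}\label{sec:main}

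\noindent{\bf Measures which no modulus splits.}
We begin with the case in which the family $\cE$ is trivial.

\begin{proposition}\label{prop:primitive}
Let $\varpi$ be an admissible measure on a compact group $H$. Let
$\mu\in L^1(\varpi)$ be a non-zero $\Lambda$-valued measure with support
group $K$, and suppose that
\[
r\mu\in\{0,\mu\}\quad\text{for all }r\in\Mod(\varpi).
\]
Then $\mu=f\,m_K$, where $f$ is a linear combination of irreducible
characters of $K$.
\end{proposition}

\begin{proof}
The measure $\mu$ is central in $M(K)$, so it suffices to prove that
\[
\Sigma=\{\sigma\in\wh K:\hat\mu(\sigma)\ne0\}
\]
is finite. Put $\nu=|\mu|$ and $\eps=\gamma^2/(18\norm\mu)$.

The operators $U_gF=F\circ\alpha_g^{-1}$ form a continuous unitary
representation of $H$ on $L^2(\nu)$. Hence the finite rank orthogonal
projections $Q$ which commute with it form a directed family increasing to
$I$. We let $Q$ and $U_g$ act on Hilbert space valued functions as
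$Q\otimes I$ and $U_g\otimes I$.

\smallskip\noindent\emph{Step 1. There is one such $Q$ for which}
\begin{equation}\label{eq:tight}
\norm{(I-Q)(\pi(\cdot)\xi)}_{L^2(\nu)}^2<\eps
\end{equation}
\emph{whenever $\pi\in\wh H$, $\hat\mu(\pi)\ne0$ and $\xi$ is a unit vector.}

For an orthonormal basis $(f_j)$ of the range of $Q$, put
\[
\Omega_Q=\sum_j(\bar f_j\nu)^**(\bar f_j\nu)\in L^1(\varpi).
\]
This measure does not depend on the basis. Since the range of $Q$ is
invariant, $\Omega_Q$ is central. For any unital $*$-representation $\Pi$ of
$L^1(\varpi)$ we have, in the notation of \eqref{eq:density},
\begin{equation}\label{eq:omega}
\langle\Pi(\Omega_Q)\xi,\xi\rangle
=\sum_j\Bigl\|\int\bar f_jF_\xi\,d\nu\Bigr\|^2
=\norm{QF_\xi}_{L^2(\nu)}^2 .
\end{equation}
In particular, the left side of \eqref{eq:tight} equals
$\norm\mu-\wh{\Omega_Q}(\pi)$.

Let $\mathfrak A$ be the enveloping C*-algebra of $L^1(\varpi)$, and let
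$\mathfrak Z$ be the unital central C*-subalgebra generated by the central
measures in $L^1(\varpi)$. By \eqref{eq:omega}, the image of $\Omega_Q$ in
$\mathfrak Z$ increases with $Q$. Each $\pi\in\wh H$ defines a character of
$\mathfrak Z$.

Suppose that no $Q$ is as required. Then the sets
\[
\{\varphi\in\operatorname{Spec}\mathfrak Z:
|\varphi(\mu)|\ge\gamma,\ \varphi(\Omega_Q)\le\norm\mu-\eps\}
\]
are non-empty and compact, and they decrease with $Q$. Let $\varphi$ belong
to all of them. Extend $\varphi$ to a pure state of $\mathfrak A$, and let
$\Pi$ be the associated irreducible representation. Then
$\Pi(z)=\varphi(z)I$ for $z\in\mathfrak Z$.

Let $r$ be the modulus given by Proposition~\ref{prop:polar}. As
$\Pi(\mu)\ne0$, we have $r\mu\ne0$. By hypothesis $r\mu=\mu$, so $r=1$
$\nu$-almost everywhere. For a unit vector $\xi$, \eqref{eq:omega} now yields
\[
\sup_Q\varphi(\Omega_Q)=\norm{F_\xi}_{L^2(\nu)}^2=\int r^2\,d\nu=\norm\mu .
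\]
This contradicts the choice of $\varphi$.

\smallskip\noindent\emph{Step 2. The degrees of the members of $\Sigma$ are
bounded.}

Fix $Q$ as in Step 1. Give each matrix algebra $M_d$ the normalised
Hilbert-Schmidt norm $\norm\cdot_2$, so that $\norm I_2=1$. Since $\nu$ is
carried by $K$, we may regard $\sigma\in\Sigma$ as an element of
$L^2(\nu;M_{d_\sigma})$, of norm $\norm\mu^{1/2}$. There is $\pi\in\wh H$
with $\sigma\subset\pi|_K$, and then $\hat\mu(\pi)=\hat\mu(\sigma)\ne0$.
Averaging \eqref{eq:tight} over an orthonormal basis of the space of
$\sigma$, we get
\begin{equation}\label{eq:tight2}
\norm{\sigma-Q\sigma}_{L^2(\nu)}<\sqrt\eps,\qquad\sigma\in\Sigma .
\end{equation}

The set $V=\{g\in K:\norm{(U_g-I)Q}^2\norm\mu<\eps\}$ is a neighbourhood of
$e$ in $K$, because $Q$ has finite rank. For $g\in V$, \eqref{eq:tight2}
gives $\norm{U_g\sigma-\sigma}_{L^2(\nu)}\le3\sqrt\eps$. Equivalently,
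\[
\int_K\norm{\sigma(x)\sigma(g)\sigma(x)^*-\sigma(g)}_2^2\,d\nu(x)\le9\eps .
\]
The invariant vectors of the representation
$a\mapsto\sigma(x)a\sigma(x)^*$ on $M_{d_\sigma}$ are the scalars. Apply
Proposition~\ref{prop:gap} to this representation and to the vector
$\sigma(g)-\psi_\sigma(g)I$. We obtain
\[
1-|\psi_\sigma(g)|^2\le\frac{9\eps\norm\mu}{\gamma^2}=\frac12,
\qquad g\in V .
\]
Consequently
$d_\sigma^{-2}=\int_K|\psi_\sigma|^2\,dm_K\ge m_K(V)/2$.

\smallskip\noindent\emph{Step 3. The set $\Sigma$ is finite.}

Otherwise infinitely many of its members have the same degree $d$. For these,
the functions $Q\sigma$ lie in a bounded subset of a finite-dimensional
space. So there are inequivalent $\sigma,\sigma'\in\Sigma$ of degree $d$ with
$\norm{Q\sigma-Q\sigma'}_{L^2(\nu)}<\sqrt\eps$. By \eqref{eq:tight2},
\[
\int_K\norm{\sigma(x)\sigma'(x)^*-I}_2^2\,d\nu(x)\le9\eps .
\]
By Schur's lemma, the representation $a\mapsto\sigma(x)a\sigma'(x)^*$ has no
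non-zero invariant vector. Proposition~\ref{prop:gap}, applied to the vector
$I$, gives $1\le9\eps\norm\mu/\gamma^2=1/2$, which is absurd.
\end{proof}

\medskip\noindent{\bf The general case.}

\begin{theorem}\label{thm:main}
Let $G$ be a locally compact group. For a central measure $\mu\in M(G)$ the
following are equivalent:

{\bf (i)} $\mu$ is a linear combination of central idempotents;

{\bf (ii)} there are a compact normal subgroup $H$ of $G$ and subgroups
$K_1,\dots,K_k$ of $H$, each with finitely many conjugates in $G$, such that
\[
\mu=\sum_{j=1}^kf_j\,m_{K_j},
\]
where $f_j$ is a linear combination of irreducible characters of $K_j$.

The summands in {\rm(ii)} can be chosen mutually singular and permuted by
conjugation. If $\mu$ is $\Lambda$-valued, this can be done with
$k<3\lfloor\norm\mu/\gamma_\Lambda\rfloor!$. In particular,
$k<3\lfloor\norm\mu\rfloor!$ for a central idempotent.
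\end{theorem}

\begin{proof}
If (ii) holds, then $\mu$ is finite-valued by
Proposition~\ref{prop:converse}, applied to $H$. This gives (i).

Conversely, let $\mu\ne0$ be $\Lambda$-valued. Its support group $H$ is
normal, and it is compact by Theorem~\ref{thm:support}. The measure
\[
\varpi=\delta_e+\sum_{j=1}^\infty(4\norm\mu)^{-j}(|\mu|+|\mu|^*)^{*j}
\]
is admissible on $H$ and central in $M(G)$, and $\mu\in L^1(\varpi)$. Let
$\cE$ be the finite family of Proposition~\ref{prop:finite}. For $E\in\cE$
put
\[
E^\circ=E\setminus\bigcup\{E'\in\cE:E'\subsetneq E\},\qquad
\mu_E=\mu|_{E^\circ}.
\]
Since $\cE$ contains $H$ and is closed under intersections, the sets
$E^\circ$ partition $H$ up to $|\mu|$-null sets. So $\mu$ is the sum of the
mutually singular measures $\mu_E$. Conjugation by an element of $G$
preserves $\varpi$, $\Mod(\varpi)$ and $\mu$. It therefore permutes $\cE$,
and it permutes the measures $\mu_E$ accordingly. Hence the support group
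$K_E$ of a non-zero $\mu_E$ has finitely many conjugates in $G$.

It remains to show that each non-zero $\mu_E$ is of the form $f\,m_{K_E}$,
with $f$ a linear combination of irreducible characters. We use induction on
$t=|\mu|(E)$, which takes finitely many values. Assume the assertion for all
$E'\in\cE$ with $|\mu|(E')<t$, and put
\[
\lambda=\sum_{|\mu|(E')<t}\mu_{E'} .
\]
This measure is central, so it is finite-valued by
Proposition~\ref{prop:converse}. Thus $\mu'=\mu-\lambda$ is a finite-valued
element of $L^1(\varpi)$. Moreover, $\lambda$ is the restriction of $\mu$ to
the union of the members of $\cE$ of measure less than $t$. That union meets
$E$ in $E\setminus E^\circ$, so $\mu'|_E=\mu_E$.

Choose $r\in\Mod(\varpi)$ with $E=E_r$, and let $S=\{x:r(x)=1\}$. Then
$1_S=\lim_nr^n$ is a modulus, and $1_S\mu'=\mu_E$. Put $\varpi_0=1_S\varpi$,
and let $H_0$ be its support group. Multiplication by $1_S$ is a unital
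homomorphism of $L^1(\varpi)$ onto $L^1(\varpi_0)$. Hence $\varpi_0$ and
$\mu_E$ commute with all of $L^1(\varpi_0)$. For $x\in\supp\varpi_0$, the
point mass $\delta_x$ is a weak* limit of probability measures in
$L^1(\varpi_0)$. Convolution is separately weak* continuous, so $\varpi_0$
and $\mu_E$ commute with these point masses. They are therefore central in
$M(H_0)$.

Since $\varpi_0*\varpi_0=1_S(\varpi*\varpi)\ll\varpi_0$, the measure
$\varpi_0$ is admissible on $H_0$. Also $\mu_E$ satisfies every polynomial
equation which $\mu'$ satisfies, so it is finite-valued on $H_0$.

Let $r'\in\Mod(\varpi_0)$, and extend it by $0$ off $S$. As $1_S$ is
multiplicative, the extension belongs to $\Mod(\varpi)$, and
$E_{r'}\subset E$. If $E_{r'}=E$, then $r'\mu_E=\mu_E$. Otherwise $E_{r'}$ is
disjoint from $E^\circ$, and $r'\mu_E=0$. Thus
Proposition~\ref{prop:primitive} applies to $H_0$, $\varpi_0$ and $\mu_E$.
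This completes the induction. The bound on $k$ is the bound on the size of
$\cE$ from Proposition~\ref{prop:finite}.
\end{proof}

\medskip\noindent{\bf The coset ring of the dual of a compact group.}

\begin{definition}
For a compact group $G$, let $\mathcal R(\wh G)$ be the Boolean algebra of
subsets of $\wh G$ generated by the sets
\[
\{\pi\in\wh G:[\pi|_K:\rho]=t\,d_\pi\},
\]
where $K$ is a subgroup with finitely many conjugates, $\rho\in\wh K$ and
$t\ge0$.
\end{definition}

The closed two-sided ideals of $L^1(G)$ are the spaces
\[
I_E=\{f\in L^1(G):\pi(f)=0\text{ for }\pi\notin E\},\qquad E\subset\wh G;
\]
see \cite[\S38]{HR}.

\begin{corollary}\label{cor:ring}
Let $G$ be a compact group and $E\subset\wh G$. The following are equivalent:

{\bf (i)} $1_E=\hat\mu$ for a central measure $\mu$;

{\bf (ii)} $E\in\mathcal R(\wh G)$;

{\bf (iii)} $I_E$ is a complemented subspace of $L^1(G)$.
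\end{corollary}

\begin{proof}
If (i) holds, then by Theorem~\ref{thm:main} the function $1_E$ is a linear
combination of finitely many functions $p_{K,\rho}$. Each of these has finite
range. So $E$ is a finite union of finite intersections of their level sets,
which gives (ii).

Conversely, $p_{K,\rho}$ is the transform of the central measure
$\int_G\alpha_g(\overline{\chi_\rho}\,m_K)\,dm_G(g)$. Its range is finite, so
the indicator function of each of its level sets is a polynomial in
$p_{K,\rho}$. The sets which satisfy (i) form a Boolean algebra, so (ii)
implies (i).

Under (i), convolution by $\mu$ is a projection onto $I_E$. Under (iii), we
average a projection onto $I_E$ over left and right translations, as in
\cite{rudin62}. The result is a projection onto $I_E$ which commutes with
both. By Wendel's theorem \cite{wendel} it is convolution by a measure. This
measure is central and has transform $1_E$.
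\end{proof}

\begin{remark}
If $G$ is abelian or connected, then a subgroup with finitely many conjugates
is normal. For normal $K$, Clifford's theorem shows that $p_{K,\rho}$ is a
multiple of the indicator function of the hypercoset
$\{\pi:\rho\subset\pi|_K\}$. In these cases $\mathcal R(\wh G)$ is therefore
the coset ring of \cite{cohen} or the hypercoset ring of \cite{rider73}.
\end{remark}

\section{Amenability of central group algebras}\label{sec:amen}

Let $G$ be compact, and identify the dual of $G\times G$ with
$\wh G\times\wh G$. For abelian $G$ the diagonal
$\Delta=\{(\pi,\pi):\pi\in\wh G\}$ is a subgroup, and so belongs to the coset
ring. We determine all compact groups with the latter property. The argument
uses only the existence of the corresponding measure, and not the form given
to it by Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:amen}
For a compact group $G$ the following are equivalent:

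{\bf (i)} $ZL^1(G)$ is amenable;

{\bf (ii)} $\Delta\in\mathcal R(\wh{G\times G})$;

{\bf (iii)} $G$ has an open abelian subgroup.
\end{theorem}

\begin{proof}
That (iii) implies (i) is proved in \cite{AC}.

Assume (i). By \cite{johnson} there is a bounded net $(M_i)$ in the
projective tensor square of $ZL^1(G)$ such that
\[
a\cdot M_i-M_i\cdot a\to0,\qquad \operatorname{mult}(M_i)*a\to a
\]
for all $a\in ZL^1(G)$. Regard the $M_i$ as central measures on $G\times G$.
Taking $a=d_\pi\overline{\chi_\pi}$, we see that
$\wh{M_i}(\pi,\sigma)\to1_\Delta(\pi,\sigma)$. A weak* cluster point of the
net has transform $1_\Delta$, so (ii) holds by Corollary~\ref{cor:ring}.

Assume (ii). Let $\mu$ be the central measure on $G\times G$ with
$\hat\mu=1_\Delta$, and let $\nu$ be the second marginal of $|\mu|$. For
$\pi\ne\sigma$ we have
\[
1=\int\psi_\pi(x)\bigl(\psi_\pi(y)-\psi_\sigma(y)\bigr)\,d\mu(x,y)
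\le\int_G|\psi_\pi-\psi_\sigma|\,d\nu .
\]
Hence, with $c=1/\norm\nu$,
\begin{equation}\label{eq:sep}
\int_G|\psi_\pi-\psi_\sigma|^2\,d\nu\ge c\qquad(\pi\ne\sigma).
\end{equation}

Suppose that (iii) fails. By Moore's theorem \cite{moore}, this is equivalent
to the degrees $d_\pi$ being unbounded. Take a sequence in $\wh G$ with
unbounded degrees, and pass to the quotient of $G$ by the intersection of the
kernels. The quotient is metrisable, it still fails (iii), and it satisfies
\eqref{eq:sep} for the image of $\nu$. So we may assume that $G$ is
metrisable.

Let $w(x)$ be the Haar measure of the centraliser $C_G(x)$. Then $w(x)>0$
exactly when $x\in C_G(U)$ for some open normal subgroup $U$. The groups
$C_G(U)$ form a countable directed family. Hence one of them, $A=C_G(U)$,
satisfies $\int_{G\setminus A}w\,d\nu<c/8$. The subgroup $A$ is normal. It
has infinite index, since otherwise $A\cap U$ would be open and abelian. For
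an open neighbourhood $V$ of $e$, put
\[
w_V(x)=m_G\{g:gxg^{-1}x^{-1}\in V\}.
\]
Along a decreasing base of neighbourhoods, $w_V$ decreases to $w$. Fix $V$
such that
\begin{equation}\label{eq:small}
\int_{G\setminus A}w_V\,d\nu<c/8 .
\end{equation}

Let $h$ be a continuous positive definite class function which vanishes off
$V$ and has $h(e)=1$. For instance, take a multiple of $1_W*1_W$ for a small
symmetric invariant neighbourhood $W$. Then $h=\sum_\pi p(\pi)\psi_\pi$ for a
probability distribution $p$ on $\wh G$. Choose a finite set $F\subset\wh G$
with $p(F)\ge1/2$. Since $G/A$ is infinite, there is $\tau\in\wh G$, trivial
on $A$, which occurs in none of the representations $\bar\pi\otimes\pi$ with
$\pi\in F$. Write
\[
\psi_\pi\psi_\tau=\sum_\sigma q(\pi,\sigma)\psi_\sigma,\qquad
q(\pi,\sigma)=\frac{[\pi\otimes\tau:\sigma]\,d_\sigma}{d_\pi d_\tau}.
\]
Each $q(\pi,\cdot)$ is a probability distribution, and $q(\pi,\pi)=0$ for
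$\pi\in F$. If $q(\pi,\sigma)>0$, then $\pi|_A$ and $\sigma|_A$ have a common
constituent. In that case $\psi_\pi=\psi_\sigma$ on $A$, by Clifford's
theorem.

By Schur's lemma,
$|\psi_\pi(x)|^2=\int_G\psi_\pi(gxg^{-1}x^{-1})\,dm_G(g)$. It follows that
\begin{align*}
\sum_\pi p(\pi)|\psi_\pi(x)|^2
&=\int_Gh(gxg^{-1}x^{-1})\,dm_G(g)\le w_V(x),\\
\sum_{\pi,\sigma}p(\pi)q(\pi,\sigma)|\psi_\sigma(x)|^2
&=\int_G(h\psi_\tau)(gxg^{-1}x^{-1})\,dm_G(g)\le w_V(x).
\end{align*}
Combining these bounds with \eqref{eq:sep} and \eqref{eq:small}, we obtain
\[
\frac c2\le\sum_{\pi,\sigma}p(\pi)q(\pi,\sigma)
\int_{G\setminus A}|\psi_\pi-\psi_\sigma|^2\,d\nu
\le4\int_{G\setminus A}w_V\,d\nu<\frac c2 .
\]
This contradiction proves (iii).
\end{proof}

\end{document}
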